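\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rme}{\mathrm{e}}

\begin{document}

\title{\bf\Large Algebraic area between lattice random walks\\ and Brownian curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare, path by path, the algebraic area of a random walk with L\'evy's area of a Brownian curve. An $n$-step walk on the honeycomb, square or triangular lattice, open or closed, can be coupled to a Brownian curve so that, at all times, both their distance and the algebraic area enclosed between them are at most a power of $\log n$. Up to the power of the logarithm, this is the Koml\'os--Major--Tusn\'ady theorem for the Heisenberg group. Unlike the classical theorem, it holds if and only if the third moments of the steps vanish. For all other walks, including the chiral walks associated with $g=3$ exclusion, every coupling leaves an error $n^c$ with $c>0$. The results hold in every dimension $d\ge2$.
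\end{abstract}

\tableofcontents

\section{Introduction}

The algebraic area of a closed planar curve is the integral of its winding number over the plane. For an open curve one first joins the two ends by a chord \cite{open}. On a lattice this area governs the motion of a charged particle in a uniform magnetic field: if $C_{\bf n}(A)$ counts the closed walks of length ${\bf n}$ and area $A$, then $\sum_A C_{\bf n}(A){\rm Q}^A$ is the ${\bf n}$-th moment of a Hofstadter Hamiltonian \cite{Hof} with phase ${\rm Q}$ per cell. This identity has produced explicit enumerations for the square lattice \cite{OW}, for chiral three-step walks on the triangular lattice \cite{OP}, and for the honeycomb lattice \cite{GOP}. The square and honeycomb walks correspond to particles with exclusion statistics $g=2$, and the chiral walks to $g=3$.

These enumerations are lattice versions of L\'evy's law \cite{Levy,signed}, by which the area of a Brownian loop of duration $t$ has density $\frac{\pi}{2t}\cosh^{-2}(\pi A/t)$. Convergence to this law was studied in \cite{BCBC,MN}. Since a walk together with its area is a random walk on the Heisenberg group, one also has local and central limit theorems with rates \cite{DH,BB}, and convergence in law of the whole process \cite{BFH}.

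A stronger form of the continuum limit compares the curves themselves. Koml\'os, Major and Tusn\'ady (KMT) showed that a centered walk with exponential moments can be kept within distance $O(\log n)$ of a Brownian motion for $n$ steps \cite{KMT}. This order cannot be lowered unless the steps are Gaussian \cite{Bartfai}, and it persists in higher dimensions \cite{Einmahl,Zaitsev}. For the area much less is known. Davie \cite{Davie}, followed by Flint and Lyons \cite{FL}, applied the KMT construction to the areas swept within the steps, when the increments themselves are Gaussian and are shared by the two paths. For general walks, the pathwise estimates known to us, such as those of Friz and Kifer \cite{FK}, leave an error that is a power of $n$. The difficulty is visible geometrically. Two curves that stay at unit distance for $n$ steps bound a ribbon of about $n$ cells of both orientations, so one expects an area of order $\sqrt n$ between them.

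Can the two curves be chosen so that this area stays logarithmic as well? We show that the answer is yes for the honeycomb, square and triangular lattices, and no for the chiral walks. In general it is decided by the third moments of a single step, which play no such role in the classical theorem.

The positive result combines three standard tools: Lindeberg's replacement of one step at a time, the integration by parts of Malliavin and Bismut (see \cite{Nualart}), and Strassen's coupling theorem \cite{Strassen}. The point is to arrange the integration by parts so that the effect of one replacement decays along the path at a summable rate. The negative result comes from a test polynomial that detects the third moment but is almost insensitive to small displacements. It is related in spirit to two known facts about the Heisenberg group: the constant in the gradient bound for its heat semigroup exceeds one \cite{DM}, and co-adapted couplings of its Brownian motions do not stay at bounded distance \cite{BJ}. Our couplings are not assumed to be adapted.

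Section \ref{sec:set} defines the area between two curves and states the results. Section \ref{sec:up} constructs the coupling, and Section \ref{sec:low} establishes the obstruction for skewed walks. Open questions are collected in the Conclusions, and two routine estimates in the Appendices.

\section{Algebraic area between two curves}\label{sec:set}

\subsection{Walks and their areas}

Let $d\ge2$. For $v,w\in\R^d$ put $v\wedge w=vw^T-wv^T$. Let $\G$ be the set of pairs $(v,a)$, with $v\in\R^d$ and $a$ an antisymmetric $d\times d$ matrix, with the product
\begin{equation}\label{law}
(v,a)(v',a')=\big(v+v',\ a+a'+\tfrac12 v\wedge v'\big).
\end{equation}
A curve is encoded by its displacement $v$ and by the algebraic areas $a$ of its projections on the coordinate planes. Then (\ref{law}) describes the concatenation of curves. For $d=2$, $a$ is a single number and $\G$ is the Heisenberg group. The inverse of $(v,a)$ is $(-v,-a)$, and $\tau\mapsto(\tau v,\tau a)$ is a one-parameter subgroup, so we use the same letter for an element and for the corresponding direction. We write $|(v,a)|=|v|+|a|$ with Euclidean norms. The coordinates of $v$ are given degree $1$ and those of $a$ degree $2$.

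A walk is a product $\bS_k=(S_k,A_k)=Y_1\cdots Y_k$ of independent copies of a step $Y=(\xi,\eta)$. We always assume that
\begin{equation}\label{hyp}
\E\xi=0,\quad \E\,\xi\xi^T=1,\quad \E\eta=0,\quad \E\,\eta\otimes\xi=0,\quad \E\,\rme^{\tau|Y|}<\infty
\end{equation}
for some $\tau>0$. For straight steps $\eta=0$, and (\ref{hyp}) only requires a centered step with exponential moments and normalized covariance. The walk is called \emph{skewed} if $\E\,\xi^{\otimes3}\ne0$.

Simple walks on the square, triangular and cubic lattices are symmetric, hence not skewed. On the honeycomb lattice, let $\epsilon_1,\epsilon_2,\epsilon_3$ be unit vectors at $120^\circ$ and take two moves as one step:
\[
\xi=\epsilon_i-\epsilon_j,\qquad \eta=-\tfrac12\,\epsilon_i\wedge\epsilon_j ,
\]
with $i,j$ independent and uniform. Then (\ref{hyp}) holds and $\xi$ is symmetric, so this walk is not skewed either. The chiral walk of \cite{OP} has $\xi=\sqrt2\,\epsilon_i$ and $\eta=0$. It is skewed, since $\E(\xi\cdot\epsilon_1)^3=1/\sqrt2$.

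A \emph{closed walk} is a walk conditioned on $S_n=0$. In that case we assume that $Y$ takes finitely many values, that $\xi$ lies in a lattice, and that $n$ runs over the lengths for which $S_n=0$ is possible. On the honeycomb lattice this is the uniform measure on the walks counted in \cite{GOP}.

\subsection{Comparison with L\'evy's area}

Let $\bB_t=(B_t,\cA_t)$ be a standard Brownian motion together with its L\'evy area $\cA_t=\frac12\int_0^tB\wedge dB$. Closed walks are compared with the Brownian loop, for which $B_n=0$. Define
\begin{equation}\label{hz}
(h_k,z_k)=\bS_k^{-1}\bB_k,\qquad\text{that is,}\qquad h_k=B_k-S_k,\quad z_k=\cA_k-A_k-\tfrac12S_k\wedge B_k .
\end{equation}
Thus $z_k$ is the algebraic area of the loop that follows the Brownian curve up to time $k$, goes straight to $S_k$, and returns along the walk. The quantity $|h_k|+|z_k|^{1/2}$ is equivalent to the left-invariant Carnot--Carath\'eodory distance between $\bS_k$ and $\bB_k$.

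\begin{theorem}\label{T1}
There is a constant $C$, depending only on $d$, with the following property. For every walk satisfying (\ref{hyp}), every $K>0$ and all large $n$, there is a coupling with Brownian motion such that, with probability at least $1-n^{-K}$,
\[
\max_{k\le n}|h_k|\le(\log n)^C,\qquad
\max_{k\le n}|z_k|\le
\begin{cases}(\log n)^C&\text{if the walk is not skewed,}\\ \sqrt n\,(\log n)^C&\text{if it is skewed.}\end{cases}
\]
For closed walks and Brownian loops there is a coupling for which the same bounds hold with probability tending to $1$.
\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $c>0$ such that, for every skewed walk satisfying (\ref{hyp}), open or closed, and every sequence of couplings,
\[
\mathbb P\Big(\max_{k\le n}\big(|h_k|+|z_k|^{1/2}\big)\le n^c\Big)\longrightarrow0 .
\]
\end{theorem}

Since $\cA_k-A_k=z_k+\frac12S_k\wedge h_k$, Theorem \ref{T1} also shows that for every walk, skewed or not, the two areas measured from the origin differ by at most $\sqrt n$ times a power of $\log n$. In physical terms, $z_k$ is the gauge invariant comparison. In a uniform field, the magnetic phases of the two curves, once transported to the same point, differ by the field times $z_k$.

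\section{Coupling walks to Brownian curves}\label{sec:up}

Let $N=3$ if the walk is not skewed and $N=2$ otherwise, and let $\zeta_1$ be a standard Gaussian vector in $\R^d$. The three steps
\begin{equation}\label{three}
Y,\qquad(\zeta_1,0),\qquad\bB_1
\end{equation}
have exponential moments and give the same mean to every polynomial of degree at most $N$. We pass from the first to the second, and from the second to the third, by replacing one step at a time. The order of the replacements ensures that all steps after the one being replaced are of the second kind.

Throughout this section $T$ is a time horizon and $m\ge\log T$ is a power of $2$, larger than a constant depending on the law of $Y$. The letter $C$ denotes constants depending only on $d$, while $c>0$ may also depend on the law of $Y$. Both may change from line to line.

\subsection{Gaussian polygons}

Let $\zeta=(\zeta_1,\dots,\zeta_T)$ be independent standard Gaussian vectors, and put
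\[
P_k=\zeta_1+\dots+\zeta_k,\qquad \bar P_k=\tfrac12(P_{k-1}+P_k),\qquad \bP_k=(\zeta_1,0)\cdots(\zeta_k,0).
\]
Differentiate $\bP_k$ with respect to $\zeta$ in a direction $e=(e_1,\dots,e_T)$. By (\ref{law}), it moves as if multiplied on the left in the direction
\begin{equation}\label{left}
\Big(\sum_{i\le k}e_i,\ \sum_{i\le k}\bar P_i\wedge e_i\Big),
\end{equation}
or, equivalently, on the right in the direction
\begin{equation}\label{right}
\Big(\sum_{i\le k}e_i,\ \sum_{i\le k}(\bar P_i-P_k)\wedge e_i\Big).
\end{equation}

Let $\ell\le T$ be a multiple of $2m$. We construct a deformation of the first $\ell$ steps that multiplies all later points on the left in a prescribed direction. Cut $\{1,\dots,\ell\}$ into $m$ equal blocks. Let $\beta_s(i)$ equal $\sqrt{m/\ell}$ on the first half of block $s$, $-\sqrt{m/\ell}$ on its second half, and $0$ elsewhere. Since $\sum_i\beta_s(i)=0$, the vector
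\[
\sum_i\beta_s(i)\bar P_i=\sigma\theta_s
\]
involves only the steps of block $s$. Here $\theta_1,\dots,\theta_m$ are independent standard Gaussian vectors, and $\sigma$ lies between two absolute positive multiples of $\ell/m$. The matrix $W_\ell=\sum_s\theta_s\theta_s^T$ is almost surely invertible. For $X=(v,a)$, define a vector field $u^X_\ell$ on the space of the $\zeta$'s by
\begin{equation}\label{control}
(u_\ell^X)_i=\frac v\ell-\frac1{2\sigma}\sum_s\beta_s(i)\,a'W_\ell^{-1}\theta_s\quad(i\le\ell),\qquad
a'=a-\frac1\ell\sum_{i\le\ell}\bar P_i\wedge v,
\end{equation}
its other components being zero. We have $\sum_s\theta_s\wedge a'W_\ell^{-1}\theta_s=-2a'$, so (\ref{left}) equals $X$ for every $k\ge\ell$. In other words, \emph{on functions of $(\bP_k)_{k\ge\ell}$, the field $u_\ell^X$ acts as left multiplication in the direction $X$.}

Sizes will be tracked as follows. A function of $\zeta$ is \emph{tame} if it is a sum of at most $m^C$ terms, each consisting of a coefficient of modulus at most $m^C$ times at most $C$ factors. Each factor is either a linear form $e\cdot\zeta$ with $|e|\le1$ or an entry of some $W_\ell^{-1}$. An \emph{$\ell$-field} is a sum of at most $m^C$ vector fields $fe$, where $f$ is tame and $e$ is a constant vector with $|e|\le1$ supported on the first $\ell$ steps. By (\ref{control}), for $|X|\le1$,
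\begin{equation}\label{size}
u_\ell^{(v,0)}=\ell^{-1/2}\times(\ell\text{-field}),\qquad u_\ell^{(0,a)}=\ell^{-1}\times(\ell\text{-field}).
\end{equation}

Write $\delta(V)=\zeta\cdot V-\operatorname{div}V$ for the Gaussian divergence. Products and unit directional derivatives of tame functions are tame. Hence the divergence of an $\ell$-field is tame, and the commutator of two $\ell$-fields is an $\ell$-field. We use these operations only a bounded number of times.

Appendix A proves three facts. First, $\E[V\Psi]=\E[\delta(V)\Psi]$ for every $\ell$-field $V$ and every smooth $\Psi$ with derivatives of polynomial growth. Second, tame functions satisfy
\begin{equation}\label{Lp}
\|f\|_{L^p}\le m^C,\qquad p=\lfloor m/C\rfloor .
\end{equation}
Third, any $f$ obeying (\ref{Lp}) satisfies, for bounded $\psi\ge0$,
\begin{equation}\label{tail}
\E\,|f|\psi\le m^C\,\E\psi+\rme^{-cm}\sup\psi .
\end{equation}

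\subsection{Integration by parts on all scales}

Let $\ell_j=2^j\ell_0$, where $\ell_0=m^{C_0}$ and the integer $C_0\ge2$ will be fixed in the next subsection. For a vector field $u$ put $u^*f=\delta(fu)$.

\begin{lemma}\label{L1}
Let $X_1,\dots,X_s$, with $s\le4$, have norm at most $1$. Suppose that each is of the form $(v,0)$, of degree $1$, or $(0,a)$, of degree $2$, and let $\nu$ be the sum of their degrees. Put
\[
w_j=(u_{\ell_j}^{X_1})^*\cdots(u_{\ell_j}^{X_s})^*\,1 .
\]
Then $w_j$ is $\ell_j^{-\nu/2}$ times a tame function. Moreover $w_j-w_{j+1}=\delta(V_j)$, where $V_j$ is $\ell_j^{-\nu/2}$ times an $\ell_{j+1}$-field and does not move $\bP_k$ for any $k\ge\ell_{j+1}$.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{size}). We prove the second by induction on $s$, the case $s=0$ being trivial. Write $u=u_{\ell_j}^{X_1}$ and $u'=u_{\ell_{j+1}}^{X_1}$. Let $\tilde w_j$ and $\tilde V_j$ be the objects associated with $X_2,\dots,X_s$. Then
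\[
w_j-w_{j+1}=u^*\delta(\tilde V_j)+\delta\big(\tilde w_{j+1}(u-u')\big).
\]
For a test function $\Psi$ supported where the matrices $W_\ell$ are invertible,
\[
\E\big[\Psi\,u^*\delta(\tilde V_j)\big]=\E\big[\tilde V_ju\Psi\big]=\E\big[\delta(u)\,\tilde V_j\Psi+[\tilde V_j,u]\Psi\big].
\]
We may therefore take
\[
V_j=\delta(u)\tilde V_j+[\tilde V_j,u]+\tilde w_{j+1}(u-u'),
\]
which has the stated size. Now consider functions of $(\bP_k)_{k\ge\ell_{j+1}}$. The field $\tilde V_j$ annihilates them. The fields $u$ and $u'$ agree on them and map them to functions of the same kind. So each of the three terms annihilates them.
\end{proof}

\subsection{Replacement of one step}

The next lemma says that the effect of changing one step decays along the path. It includes a weight on the final position, which will be used to close the walk.

\begin{lemma}\label{L2}
Let $Y,Y'$ be any two of the steps (\ref{three}), independent of $\zeta$, and let $\ell_0\le R\le T$. For sequences $x=(x_0,\dots,x_R)$ in $\G$, let $\omega(x)\in[0,1]$ be any smooth function of the $\R^d$ component of $x_R$. Given a closed set $\cK$ of such sequences, let $\cK^+$ consist of the sequences with terms $x_k\cdot(h_k,z_k)$, where $x\in\cK$ and
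\begin{equation}\label{profile}
|h_k|\le m^C(1+k)^{-N/2},\qquad|z_k|\le m^C(1+k)^{-(N-1)/2}.
\end{equation}
Then, writing $y\bP$ for the sequence $(y\bP_k)_k$,
\begin{equation}\label{one}
\E(\omega1_{\cK})(Y\bP)\le\big(1+m^CR^{-3/2}\big)\,\E(\omega1_{\cK^+})(Y'\bP)+\rme^{-cm}.
\end{equation}
The constants do not depend on $\omega$.
\end{lemma}

\begin{proof}
Until the last step we keep only the coordinates $\ell_0\le k\le R$. Give the space of these sequences the left-invariant norm for which the tangent vector that moves each $x_k$ on the right in the direction $(h_k,z_k)$ has length
\[
\max_k\big(k^{N/2}|h_k|+k^{(N-1)/2}|z_k|\big).
\]
Let $\Phi$ be smooth and compactly supported, with $0\le\Phi\le1$ and $\|d\Phi\|\le1$ in the dual norm. Put
\[
F(y)=\E(\omega\Phi)(y\bP),\qquad \psi=\omega\,\big(\|d\Phi\|+R^{-3/2}\Phi\big),
\]
and write $XF(y)=\frac d{d\tau}F(y\cdot\tau X)\big|_{\tau=0}$.

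\emph{Step 1: derivatives in the starting point.} Take $X_1,\dots,X_s$ as in Lemma \ref{L1}, with $\nu\ge N+1$, and let $J$ be the largest index with $\ell_J\le R$. The defining property of $u^X_{\ell_0}$ and $s$ integrations by parts give
\[
X_1\cdots X_sF(y)=\E\big[w_0\,(\omega\Phi)(y\bP)\big].
\]
By Lemma \ref{L1}, $w_0=\delta(V)+w_J$ with $V=\sum_{j<J}V_j$. The field $V$ does not move $\bP_R$, so it annihilates $\omega$. Hence
\begin{equation}\label{deriv}
X_1\cdots X_sF(y)=\E\big[\omega(y\bP)\,V\{\Phi(y\bP)\}\big]+\E\big[w_J\,(\omega\Phi)(y\bP)\big].
\end{equation}

The field $V_j$ moves $\bP_k$ only if $k<\ell_{j+1}$. For such $k$, (\ref{right}) shows that the entries of the displacement $h_k$ are $\ell_j^{(1-\nu)/2}$ times tame functions, and those of $z_k$ are $\ell_j^{(2-\nu)/2}$ times tame functions. Since $\nu\ge N+1$, these powers compensate the weights $k^{N/2}$ and $k^{(N-1)/2}$. Let $\Theta$ be the length of the tangent vector induced by $V$ at $y\bP$. It does not depend on $y$. There are at most $Cm$ values of $j$ and $T\le\rme^m$ values of $k$, and $T^{1/p}\le C$. So $\Theta$ obeys (\ref{Lp}). Also $|w_J|$ is at most $R^{-3/2}$ times the modulus of a tame function. Applying (\ref{tail}) to (\ref{deriv}), we obtain
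\begin{equation}\label{dbound}
|X_1\cdots X_sF(y)|\le m^C\,\E\psi(y\bP)+\rme^{-cm}\qquad(y\in\G).
\end{equation}

\emph{Step 2: comparison of starting points.} Let $|y|\le m$, and suppose first that $\psi$ is smooth. Then
\[
\frac d{d\tau}\E\psi\big((\tau y)\bP\big)=\E\big[\delta(u^y_{\ell_0})\,\psi\big((\tau y)\bP\big)\big],
\]
and $\delta(u^y_{\ell_0})$ is $m\ell_0^{-1/2}$ times a tame function, with constants independent of $C_0$. Fix $C_0$ so large that, by (\ref{tail}), the right side has modulus at most $\E\psi((\tau y)\bP)+\rme^{-cm}$. Gr\"onwall's inequality gives
\[
\E\psi(y\bP)\le9\,\E\psi(y'\bP)+\rme^{-cm}\qquad(|y|,|y'|\le m).
\]
By uniform approximation this holds for our continuous $\psi$. Averaging over $y'=Y'$ on the event $|Y'|\le m$, which has probability at least $1/2$, we get
\begin{equation}\label{dom}
\E\psi(y\bP)\le18\,\E\psi(Y'\bP)+\rme^{-cm}\qquad(|y|\le m).
\end{equation}

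\emph{Step 3: matching of moments.} For $y=(v,a)$, expand $\tau\mapsto F(\tau v,\tau^2a)$ to order $N$ at $\tau=0$ and evaluate at $\tau=1$. The Taylor polynomial has degree at most $N$ in $y$, so it has the same mean under $Y$ and $Y'$. The derivative of order $N+1$ is a combination, with bounded coefficients, of the terms
\[
\big((v,0)^b(0,a)^{b'}F\big)(\tau v,\tau^2a),\qquad b+b'\le N+1\le b+2b'.
\]
Each is at most $(1+|y|)^4$ times the right side of (\ref{dbound}) at the point $(\tau v,\tau^2a)$. We use (\ref{dom}) when $|y|\le m$, and the exponential moments when $|y|>m$. This gives, for some $\Lambda=m^C$,
\begin{equation}\label{key}
\big|\E(\omega\Phi)(Y\bP)-\E(\omega\Phi)(Y'\bP)\big|\le\Lambda\,\E\psi(Y'\bP)+\rme^{-cm}.
\end{equation}

\emph{Step 4: from test functions to sets.} Let $\cK_0$ be a nonempty compact set and $\varrho$ the distance to it in the length metric of our norm. Choose a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $|\chi'|\le2$. Apply (\ref{key}) to $\Phi=\chi(\varrho/2\Lambda-j)$ for an integer $j\ge0$, with $\|d\Phi\|$ replaced by its upper bound $|\chi'(\varrho/2\Lambda-j)|/2\Lambda$. This is legitimate because $\varrho$ is a locally uniform limit of averages of its left translates, and these averages are smooth, proper and $1$-Lipschitz. Put
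\[
\pi=\E(\omega1_{\cK_0})(Y\bP),\qquad \pi_j=\E(\omega1_{\varrho\le2\Lambda j})(Y'\bP),\qquad\varepsilon=\Lambda R^{-3/2}.
\]
We obtain
\[
\pi\le(1+\varepsilon)\pi_{j+1}+(\pi_{j+1}-\pi_j)+\rme^{-cm}.
\]
Thus the deficits $\Delta_j=\pi-(1+\varepsilon)\pi_j$ satisfy $2\Delta_{j+1}\le\Delta_j+\rme^{-cm}$. As $\Delta_0\le1$, it follows that $\Delta_m\le2^{-m}+\rme^{-cm}$.

Integrating along a curve of length at most $2\Lambda m$ shows that two sequences at that distance differ as in (\ref{profile}) for $k\ge\ell_0$. The extra area coming from (\ref{law}) is at most $C(\Lambda m)^2k^{-N}$, which is absorbed in the bound.

Finally we restore the coordinates $k<\ell_0$. Outside an event of probability $\rme^{-cm}$, both $Y\bP$ and $Y'\bP$ belong to the closed set $\mathcal U$ of sequences with $|x_k|\le m^C$ for all $k<\ell_0$. Any two members of $\mathcal U$ differ as in (\ref{profile}) for $k<\ell_0$, after increasing $C$. For compact $\cK$, take $\cK_0$ to be the projection of $\cK\cap\mathcal U$; the bound on $\Delta_m$ then gives (\ref{one}). Closed sets follow by exhaustion.
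\end{proof}

\subsection{Replacement of all the steps}

Let $T=n+r$ with $r\ge\ell_0$, and let $\omega:\R^d\to[0,1]$ be smooth. Start from the path made of $n$ steps $Y$ followed by $r$ Gaussian steps $(\zeta_i,0)$, weighted by the value of $\omega$ at its final position. Replace steps $n,n-1,\dots,1$ by Gaussian steps, in this order. Then replace steps $1,2,\dots,n$ by Brownian steps. When step $i$ is replaced, all later steps are Gaussian. Conditionally on the earlier steps, Lemma \ref{L2} therefore applies with $R=T-i$.

The point at time $k$ is affected only by replacements with $i\le k$. Each of these multiplies it on the right by an element bounded as in (\ref{profile}), with $k-i$ in place of $k$. We have
\[
\sum_{j<n}(1+j)^{-N/2}\le Cm,\qquad\sum_{j<n}(1+j)^{-(N-1)/2}\le Cm\,n^{(3-N)/2}.
\]
By (\ref{law}), the product of all these elements satisfies
\begin{equation}\label{final}
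|h_k|\le m^C,\qquad|z_k|\le m^Cn^{(3-N)/2}\qquad(k\le n).
\end{equation}
For a closed set $\cK$ of paths of length $n$, let $\cK^*$ be the set of paths that differ from some member of $\cK$ as in (\ref{final}). Put $f(v)=\E\,\omega(v+P_r)$. Chaining the $2n$ inequalities (\ref{one}) gives
\begin{equation}\label{chain}
\E\big[f(S_n)1_{\cK}(\bS)\big]\le\rme^{\varepsilon}\Big(\E\big[f(B_n)1_{\cK^*}(\bB)\big]+2n\,\rme^{-cm}\Big),\qquad\varepsilon=m^Cr^{-1/2}.
\end{equation}
The same inequality holds with the walk and the Brownian motion exchanged.

We now use Strassen's theorem \cite{Strassen}. Let $\mu,\mu'$ be probability measures on a Euclidean space, and consider a closed relation on it. Suppose that, for every closed set $\cK$, the set of points related to a point of $\cK$ has $\mu'$-measure at least $\mu(\cK)-\varepsilon'$. Then $\mu$ and $\mu'$ have a coupling for which the relation holds with probability at least $1-\varepsilon'$.

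For open walks take $\omega=1$, $r=\lceil n^{2K+2}\rceil$, and $m$ comparable to a sufficiently large multiple of $\log n$. Then (\ref{chain}) and Strassen's theorem give (\ref{final}) with probability at least $1-n^{-K}$. For large $n$ we have $m^C\le(\log n)^{C+1}$, which proves the first part of Theorem \ref{T1}.

For closed walks write the total length as $n+2r$. Take $m$ comparable to a large multiple of the logarithm of this length, and take $r\ge\ell_0$ to be a power of $m$, depending only on $d$, such that $\varepsilon\to0$. Choose
\[
\omega(v)=\rme^{-|v|^2/2r},\qquad\text{so that}\qquad f(v)=2^{-d/2}\,\rme^{-|v|^2/4r}.
\]
Weighting Brownian motion by $f(B_n)$ and normalizing gives exactly the law of the first $n$ steps of the Brownian loop. Weighting the walk by $f(S_n)$ and normalizing gives the law of the first $n$ steps of the closed walk, up to $o(1)$ in total variation (Appendix B).

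We have $\E f(B_n)\ge cn^{-d/2}$, so the additive error in (\ref{chain}) is negligible. Taking for $\cK$ the whole space, in both directions, shows that $\E f(S_n)/\E f(B_n)\to1$. Strassen's theorem therefore gives (\ref{final}) for the first $n$ steps, with probability tending to $1$. With probability tending to $1$, the increments of both paths during the last $2r$ steps have norm at most $m^C$ (Appendix B). By (\ref{law}) they change $(h_k,z_k)$ by at most $m^C$. This completes the proof of Theorem \ref{T1}.

\section{Chiral and other skewed walks}\label{sec:low}

Suppose that the walk is skewed. After a rotation, $\kappa=\E\,\xi_1^3>0$, where $\xi_1$ is now the first coordinate of $\xi$. Keeping only the first two coordinates is a group homomorphism that preserves (\ref{hyp}) and does not increase $|h_k|$ or $|z_k|$. So we work with $d=2$, and write $v^\perp=(-v_2,v_1)$ and $v\wedge w=v^\perp\cdot w$. In this section $C$ denotes absolute constants.

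The cube of the displacement over a long interval detects $\kappa$, but its mean can be changed by moving the path a bounded distance. We shall add to it terms of mean zero that make it much less sensitive to any displacement which keeps the enclosed area small.

\subsection{Polynomials in the increments}

For a path $x$ in $\G$ and an interval $I=[s,t]$ with integer endpoints, write
\[
x_s^{-1}x_t=\big(|I|^{1/2}\,v_I,\ |I|\,a_I\big).
\]
For Brownian motion, the normalized increments $(v_I,a_I)$ of non-overlapping intervals are independent copies of $\bB_1$. Let $\cV$ be the finite-dimensional space of polynomials of degree at most $3$ on $\G$, with the $L^2$ norm given by the law of $\bB_1$. A function of several non-overlapping increments that has degree at most $3$ in each belongs to a tensor power of $\cV$. Its Brownian $L^2$ norm, denoted $\|\cdot\|$, is the Hilbert tensor norm. In particular, a linear map acting on one factor has a norm that does not depend on the number of other factors.

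Replace each $x_t$ by $x_t\cdot(h_t,z_t)$. By (\ref{law}),
\begin{equation}\label{var}
v_I\to v_I+\frac{h_t-h_s}{|I|^{1/2}},\qquad
a_I\to a_I+\frac{v_I^\perp\cdot(h_s+h_t)}{2|I|^{1/2}}+\frac{z_t-z_s-\frac12h_s\wedge h_t}{|I|}.
\end{equation}
For a polynomial $\Psi$ in the increments, let $d\Psi$ be the part of its variation that is linear in the $h$'s and free of the $z$'s.

The basic correction is the vector
\[
\psi_I=|I|^{1/2}\big(\tfrac12v_I-\tfrac15a_Iv_I^\perp\big).
\]
It has mean zero both for Brownian motion and for the walk. Indeed, the area of a product of steps is $\sum_i\eta_i+\frac12\sum_{i<j}\xi_i\wedge\xi_j$, with $i,j$ now labelling steps, and this is uncorrelated with $\sum_i\xi_i$ by (\ref{hyp}). For a constant vector $\alpha$, (\ref{var}) gives
\begin{equation}\label{split}
\alpha\cdot h_s+\alpha\cdot d\psi_I=(T^-\alpha)\cdot h_s+(T^+\alpha)\cdot h_t,
\end{equation}
where
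\[
T^\pm\alpha=\tfrac12\alpha-\tfrac1{10}(\alpha\cdot v_I^\perp)\,v_I^\perp\pm\tfrac15a_I\,\alpha^\perp .
\]
For Brownian motion, $\E a_I^2=\frac14$ and $\E(\alpha\cdot v_I^\perp)^2|v_I|^2=4|\alpha|^2$. Given $v_I$, the variable $a_I$ is symmetric, by time reversal. Hence
\begin{equation}\label{gain}
\E|T^\pm\alpha|^2=\Big(\frac14-\frac1{10}+\frac4{100}+\frac1{100}\Big)|\alpha|^2=\frac15|\alpha|^2 .
\end{equation}
Thus adding $\alpha\cdot\psi_I$ replaces one coefficient of norm $|\alpha|$ by two coefficients of total norm $\frac2{\sqrt5}|\alpha|<\frac9{10}|\alpha|$. We now iterate this gain on shorter and shorter intervals.

\subsection{The test polynomial}

\begin{lemma}\label{L3}
There is an absolute integer $M\ge3$ with the following property. Let $q\ge1$ and $L$ be integers, with $L$ larger than a constant depending on the walk, and put $L_j=M^{q-j}L$. There is a polynomial $\Phi$ in the increments of a path on $[0,2L_0]$ such that:
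\begin{itemize}
\item[(a)] $\E\Phi(\bS)=\kappa$ and $\E\Phi(\bB)=0$.
\item[(b)] $\Phi(\bS)$ and $\Phi(\bB)$ have $L^2$ norms at most $C2^q\sqrt{L_0}$.
\item[(c)] For every $0<D\le\sqrt L$ there is a function $\cR\ge0$ of the increments, with
\[
\|\cR\|\le C\big(D(9/10)^q+D^2/\sqrt L\big),
\]
such that any perturbation with all $|h_t|\le D$ and $|z_t|\le D^2$ changes $\Phi(x)$ by at most $\cR(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{term of generation $j$} is an expression $\alpha\cdot h_t$ of the following kind. Some interval $[0,t_*]$ is partitioned into intervals $I_0,\dots,I_j$, in any order, with
\[
L_i-\sum_{i<s\le j}L_s\le|I_i|\le L_i .
\]
The time $t$ is an endpoint of one of them, and $\alpha$ is an $\R^2$-valued polynomial of degree at most $3$ in each of their increments. Note that $|I_i|\ge L_i/2$ and $t_*<2L_0$. Different terms may use different partitions.

We construct $\Phi_0,\dots,\Phi_q$ so that $d\Phi_j$ is a finite sum of terms of generation $j$ with
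\begin{equation}\label{mass}
\sum\|\alpha\|\le11\,(9/10)^j .
\end{equation}
Start from $I_0=[0,L_0]$ and $\Phi_0=\sqrt{L_0}\,(v_{I_0})_1^3$. Its mean is $\kappa$ for the walk and $0$ for Brownian motion. Its variation $d\Phi_0$ consists of two terms, each of norm $3\sqrt3$.

\emph{The inductive step.} Let $\alpha\cdot h_t$ be a term of generation $j<q$, and put $I=[t,t+L_{j+1}]$. We first separate off the dependence of $\alpha$ on $I$. If $t=t_*$, append $I$ to the partition and put $\alpha'=\alpha$. Otherwise $I$ is an initial piece of some $I_i$. Split $I_i$ into $I$ and a remainder, which takes over the index $i$. Let $\alpha'$ be the same polynomial as $\alpha$, evaluated on the normalized increment of the remainder instead of that of the old $I_i$.

In both cases $\alpha'$ does not involve $I$, and $\|\alpha'\|=\|\alpha\|$. By (\ref{law}), the effect of the splitting on one tensor factor is a linear map $\cV\to\cV\otimes\cV$ that differs from the substitution just described by $O(\sqrt{|I|/|I_i|})$. Therefore $(\alpha-\alpha')\cdot h_t$ is a term of generation $j+1$, and
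\begin{equation}\label{e1}
\|\alpha-\alpha'\|\le CM^{-1/2}\|\alpha\| .
\end{equation}

Now add to $\Phi_j$ the polynomial $\Psi=\alpha'\cdot\psi_I$. By independence it has mean zero for both processes, and
\begin{equation}\label{Psi}
\|\Psi\|\le C\sqrt{L_{j+1}}\,\|\alpha\|.
\end{equation}
By (\ref{split}),
\[
\alpha\cdot h_t+d\Psi=(T^-\alpha')\cdot h_t+(T^+\alpha')\cdot h_{t+L_{j+1}}+(\alpha-\alpha')\cdot h_t+\psi_I\cdot d\alpha' .
\]
The first two terms have total norm $\frac2{\sqrt5}\|\alpha\|$, by (\ref{gain}) and independence. By (\ref{var}), differentiating $\alpha'$ through the increment of $I_i$ produces one term at each endpoint of $I_i$. It does not raise the degree, and it multiplies norms by at most $CL_i^{-1/2}$. So $\psi_I\cdot d\alpha'$ is a sum of terms of generation $j+1$, of total norm at most
\begin{equation}\label{e2}
C\sum_{i\le j}\sqrt{L_{j+1}/L_i}\;\|\alpha\|\le CM^{-1/2}\|\alpha\|.
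\end{equation}
The constants in (\ref{e1}) and (\ref{e2}) depend neither on $M$ nor on $j$. Fix $M$ so that $\frac2{\sqrt5}$ plus these two errors is at most $\frac9{10}$. Let $\Phi_{j+1}$ be $\Phi_j$ plus the polynomials $\Psi$ of all the terms of $d\Phi_j$. Then (\ref{mass}) holds for $j+1$.

Put $\Phi=\Phi_q$. Property (a) holds because every correction has mean zero.

\emph{Property (b).} For Brownian motion it follows from (\ref{mass}) and (\ref{Psi}). For the walk, all moments of $(v_I,a_I)$ are bounded uniformly in $I$, by Burkholder's inequality. They converge to the Brownian moments as $|I|\to\infty$, for instance by Theorem \ref{T1}. So for large $L$, the norm on $\cV$ given by the walk is at most twice the Brownian norm. Each $\Psi$ has at most $q+1$ independent tensor factors, which costs at most $2^{q+1}$.

\emph{Property (c).} Let $\Psi$ be one of the polynomials added to form $\Phi_j$, or $\Psi=\Phi_0$ if $j=0$. On the tensor factor belonging to $I_i$, the perturbation (\ref{var}) acts as the identity plus a combination of finitely many fixed linear maps of $\cV$. The coefficients linear in $h$ are bounded by $C\varepsilon_i$, where $\varepsilon_i=D/\sqrt{L_i}\le1$. All the other coefficients are bounded by $C\varepsilon_i^2$.

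Expand the product over the factors, and remove $\Psi$ and $d\Psi$. In what remains, replace every coefficient by its bound and every polynomial by its modulus. This gives a function $\cR_\Psi(x)$ that dominates the remainder and does not depend on the perturbation. Since $\sum_{i\le j}\varepsilon_i\le CD/\sqrt{L_j}\le C$,
\[
\|\cR_\Psi\|\le C\Big(\sum_{i\le j}\varepsilon_i\Big)^2\|\Psi\|\le C\frac{D^2}{L_j}\|\Psi\| .
\]
By (\ref{mass}) and (\ref{Psi}), the sum of these norms over all $\Psi$ is at most $CD^2/\sqrt L$. Take $\cR=D\sum|\alpha|+\sum_\Psi\cR_\Psi$, where the first sum runs over the terms of $d\Phi_q$. Then (c) follows from (\ref{mass}).
\end{proof}

\subsection{Separation from Brownian curves}

Let $q$ be the largest integer with $\big(8M^2(10/9)^6\big)^q\le n$, and put
\[
D=(10/9)^{q/2},\qquad L=\lceil D^6\rceil .
\]
Then $D\ge n^c$ for an absolute $c>0$ and all large $n$, and Lemma \ref{L3}(c) gives $\|\cR\|\le C/D\to0$.

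Cut the first half of the time interval into $\lfloor n/4L_0\rfloor$ consecutive blocks of length $2L_0$. Denote by a bar the average over these blocks. By (b) and independence, the variances of $\overline\Phi(\bS)$ and $\overline\Phi(\bB)$ are at most $C4^qL_0^2/n\le C2^{-q}$. By (a) and the inequalities of Chebyshev and Markov, each of the events
\begin{equation}\label{events}
\overline\Phi(\bS)>\tfrac23\kappa,\qquad\overline\Phi(\bB)<\tfrac13\kappa,\qquad\overline{\cR}(\bB)<\tfrac13\kappa
\end{equation}
has probability tending to $1$. Each event concerns only one of the two processes, so this holds under every coupling. It also holds for closed walks and Brownian loops, whose first halves have bounded densities with respect to the unconditioned laws (Appendix B).

Suppose that $|h_k|+|z_k|^{1/2}\le D$ for all $k\le n$. Since $\bS_k=\bB_k\cdot(-h_k,-z_k)$, property (c) gives
\[
\overline\Phi(\bS)\le\overline\Phi(\bB)+\overline{\cR}(\bB),
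\]
which is incompatible with (\ref{events}). This proves Theorem \ref{T2}.

\section{Conclusions}

Honeycomb, square and triangular lattice walks can be made to follow Brownian curves with logarithmic accuracy, area included. Chiral walks cannot, although their areas have the same limit law. A nonzero third moment forces displacements of order one on long time scales. In the absence of area these are harmless. Once the enclosed area has to stay small, they are amplified by a fixed factor each time the scale is divided by $M$.

We have not optimized the power of the logarithm in Theorem \ref{T1}. It remains open whether $|h_k|+|z_k|^{1/2}=O(\log n)$ can be achieved, as in the classical theorem. For skewed walks, our results place the exponent of the best possible error between an absolute $c>0$ and $1/4$, and we do not know its value. It would also be interesting to extend the dichotomy to higher iterated integrals, which describe magnetic fields that vary polynomially in space.

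\appendix
\section*{Appendices}
\addcontentsline{toc}{section}{Appendices}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{Tame functions}

A linear form $e\cdot\zeta$ with $|e|\le1$ has $L^p$ norm at most $\sqrt p$. The reciprocal of a diagonal entry of $W_\ell^{-1}$ is the squared distance from one row of the $d\times m$ Gaussian matrix $(\theta_1,\dots,\theta_m)$ to the span of the other rows. It is therefore a chi-square variable with $m'=m-d+1$ degrees of freedom. For integers $p<m'/2$, the $p$-th moment of that entry is
\[
\prod_{i=1}^p(m'-2i)^{-1}\le1 .
\]
The off-diagonal entries are bounded by the largest diagonal one. H\"older's inequality now gives (\ref{Lp}).

If $\|f\|_{L^p}\le\Lambda$, then $\E\,|f|1_{|f|>3\Lambda}\le3^{1-p}\Lambda$. This gives (\ref{tail}).

Unit directional derivatives of tame functions are tame because
\[
\partial_eW_\ell^{-1}=-W_\ell^{-1}(\partial_eW_\ell)W_\ell^{-1},
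\]
and each $\partial_e\theta_s$ is a constant vector of length at most $1$.

To justify integration by parts, replace $W_\ell^{-1}$ by $(W_\ell+\tau)^{-1}$ with $\tau>0$. The field becomes smooth with polynomial growth, so the Gaussian formula applies. As $\tau\to0$, the field and its divergence converge in $L^2$ by the bounds above and dominated convergence.

\subsection{Closed walks}

Let $p_r$ be the probability mass function of $S_r$, and $\varphi_r$ the density of $B_r$. The differences of the values of $\xi$ generate a lattice of some covolume $\Omega$, and $S_r$ lies in a single coset $\mathcal C_r$ of this lattice. The classical local limit theorem \cite{Spitzer} states that
\[
\sup_{v\in\mathcal C_r}|p_r(v)-\Omega\varphi_r(v)|=o(r^{-d/2}).
\]
By tightness it follows that $\sum_{v\in\mathcal C_r}|p_r(v)-\Omega\varphi_r(v)|\to0$.

The first $n$ steps of a closed walk of length $n+2r$ have density $p_{2r}(-S_n)/p_{n+2r}(0)$ with respect to the unconditioned walk, and $-S_n\in\mathcal C_{2r}$. When $r\to\infty$ with $r\le n$,
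\[
\E\big|p_{2r}(-S_n)-\Omega\varphi_{2r}(S_n)\big|\le\max_vp_n(v)\sum_{v\in\mathcal C_{2r}}|p_{2r}(v)-\Omega\varphi_{2r}(v)|=o(n^{-d/2}).
\]
On the other hand, $\E\,p_{2r}(-S_n)=p_{n+2r}(0)$ is of order $n^{-d/2}$. Since the weight $f$ of Section \ref{sec:up} is proportional to $\varphi_{2r}$, the two normalized densities differ by $o(1)$ in $L^1$, as claimed there.

The same theorem shows that the density of the first half of a closed walk is bounded. For the Brownian loop the corresponding density is a ratio of Gaussian densities, and it is bounded too, for either half. Consequently the increments of the loop during its last $2r$ steps, areas included, have norm at most $r^2$ with probability tending to $1$, as they do for free Brownian motion. For the walk they are $O(r^2)$ because the steps are bounded.

\end{document}
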